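# Effective roots and the classification of all compact 3–manifolds and 3–orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an algorithm which decides whether two compact 3–manifolds with boundary pattern are homeomorphic. The manifolds may be non-orientable and reducible, and may contain projective planes. Hence the homeomorphism problem is solvable for knotted graphs in arbitrary compact 3–manifolds and for all compact 3–orbifolds.

We compute a root with respect to spheres, discs and projective planes, turn its components into aspherical orbifolds, and compare their groups.

## 1 Introduction

Hog-Angeloni and Matveev [13] showed that manifolds, knotted graphs and orbifolds have unique roots. Here we use roots to classify these objects.

**Theorem 1** *There is an algorithm which decides whether two given compact 3–manifolds with coloured boundary patterns are homeomorphic.*

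Such algorithms are known for orientable Haken manifolds with boundary pattern (Haken, Hemion, Waldhausen, Johannson, Matveev; see [18]), for closed orientable manifolds [14] (see also [1, 22]), and for graphs in $S^3$ [11]. From dimension four on there is none, by Markov's theorem; see [10]. Theorem 1 has been expected, but I know of no earlier proof for non-orientable manifolds, even closed ones, or for general orbifolds.

There are two obstacles.

- An irreducible manifold containing projective planes need not be Haken, and its orientable double cover does not determine it. We have to compare finite group actions.
- Prime decompositions of orbifolds are not unique [19], contrary to Conjecture 2 of [13]. We therefore never reduce along a sphere meeting the singular graph.

The use of mirrors follows Thurston and Davis [6]. Comparing graphs of groups through marked vertex groups follows Dahmani–Guirardel [4] and Dahmani–Touikan [5]. The proof depends on geometrization. It gives no bound on the running time, and it classifies knotted graphs up to homeomorphism, not up to isotopy.

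We pass freely between the PL and smooth categories. PL homeomorphisms of compact polyhedra and isomorphisms of finitely presented groups can be enumerated. So if one exists, we can find it *by search*. We use the following algorithms.

**(A1)** [14] One can compute the prime and geometric decompositions of a closed oriented 3–manifold, including the geometries and Seifert fibrations of the pieces. One can decide whether two such manifolds are related by an orientation preserving homeomorphism.

**(A2)** [4, Theorem 8.1] Let two hyperbolic groups, possibly with torsion, be given with finite lists of finite tuples of elements. One can decide whether some isomorphism takes each tuple to a conjugate of the corresponding tuple. One can compute generators of the group of automorphisms with this property.

**(A3)** [23] One can decide whether two virtually polycyclic groups are isomorphic, and compute generators of their automorphism groups.

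**(A4)** [14, 22] One can list all isometries between two orientable cusped hyperbolic 3–manifolds of finite volume.

## 2 Patterns, reductions and roots

**Definition 1** A *patterned manifold* is a compact 3–manifold $M$ with a finite graph $P\subset\partial M$ without isolated vertices. The components of $\partial M\setminus P$ are the *faces*. Vertices, edges and faces are coloured by integers, and homeomorphisms must preserve $P$ and the colours. A subset is *clean* if it misses $P$.

We use three reductions.

- An *S–reduction* cuts along an interior sphere and attaches two balls.
- A *D–reduction* cuts along a clean proper disc. Each copy of the disc joins the adjacent face.
- A *P–reduction* cuts along a two-sided interior projective plane. The two new faces get a colour reserved for this purpose.

**Definition 2** A connected patterned manifold is *terminal* if it is irreducible, its faces are incompressible, and each two-sided projective plane in it is parallel to a clean boundary component.

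We perform S–reductions first, then D–reductions, then P–reductions. The resulting terminal manifolds form the *root*. The next three lemmas tell how to recover a manifold from its root.

**Lemma 1** *Let connected patterned manifolds $M,M'$ be connected sums of irreducible factors different from $S^3$ and of $n$, respectively $n'$, sphere bundles over the circle. They are homeomorphic if and only if the following hold.*

1. *Both or neither are orientable, and $n=n'$.*
2. *The irreducible factors can be matched by homeomorphisms. In the orientable case all of these preserve orientation, for some orientations of $M$ and $M'$.*

This is the Kneser–Milnor theorem; see [12, Chapter 3] and [13, Section 3]. Its proof takes place in the interior, so patterns do not affect it.

Let $Y$ be connected and irreducible. Perform D–reductions until all faces are incompressible, discard clean balls, and call the result $Y_0$. If $Y_0$ is empty, then $Y$ is a ball or a handlebody with a single face. It is determined by this face, and it has an orientation reversing homeomorphism if it is orientable. Otherwise each face of $Y_0$ descends from a face $F$ of $Y$. An orientation of $F$ induces orientations of its descendants.

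**Lemma 2** *Every homeomorphism $Y\to Y'$ is isotopic to one taking $Y_0$ to $Y_0'$. Suppose $Y_0\ne\emptyset$. A homeomorphism $Y_0\to Y_0'$ extends if and only if, for each face $F$ of $Y$:*

1. *it takes the descendants of $F$ onto the descendants of a face $F'$ with the same Euler characteristic and orientability;*
2. *if $F$ is orientable, it takes the orientations induced from $F$ to those induced from one orientation of $F'$.*

**Proof** For $P=\emptyset$, uniqueness of $Y_0\subset Y$ up to isotopy is [13, Theorem 5]; see also [3]. That proof uses only cutting and pasting of discs, which keeps clean discs clean. As complexity function we take $\sum_F n(F)^2$, where $n(F)$ is the rank of $H_1(F;\mathbb Z_2)$ plus the number of boundary circles of $F$. Every non-trivial D–reduction lowers it.

The manifold $Y$ is obtained from $Y_0$ by attaching one compression body for each face $F$. This body is the boundary connected sum of the products $F_i\times I$ over the descendants $F_i$ and of some solid tori and solid Klein bottles. The number of these last summands is determined by $\chi(F)$.

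If $F$ is orientable, the sum is unique once the $F_i$ are oriented. If $F$ is non-orientable, we can slide a foot of a 1–handle around an orientation reversing loop. Such slides change the orientation with which any summand is attached, and they turn untwisted handles into twisted ones. So no condition on orientations remains. □

Now let $Y$ be irreducible with incompressible faces. Choose a maximal system of disjoint two-sided projective planes, none parallel to another or to a clean boundary component. It is finite by Kneser–Haken finiteness, and it cuts $Y$ into terminal pieces.

**Lemma 3** *This system is unique up to isotopy. Any family of homeomorphisms from the pieces of $Y$ to those of $Y'$ which respects the pairing of the new faces can be isotoped to a homeomorphism $Y\to Y'$.*

**Proof** (Compare [21].) A curve of intersection of two two-sided projective planes is two-sided in each of them, so it bounds a disc in each. By irreducibility and an innermost circle argument, two systems can be made disjoint. By maximality, each plane of one system is then parallel to a plane of the other.

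The second assertion holds because every homeomorphism of $\mathbb RP^2$ is isotopic to the identity. □

**Definition 3** Let $\Omega(Y)$ be the finite set consisting of the faces of $Y$, the orientations of its orientable faces, and the orientations of $Y$, if there are any. The *symbol* of a homeomorphism $Y\to Y'$ is the induced bijection $\Omega(Y)\to\Omega(Y')$.

All conditions in Lemmas 1–3 can be read from symbols. So it suffices to compute roots and to list the symbols of all homeomorphisms between two terminal manifolds.

## 3 Terminal manifolds as orbifolds

We first refine the pattern in a canonical way. A regular neighbourhood of $P$ in $\partial Y$ is a union of rectangles, one for each side of each edge. Let $K$ be the second barycentric subdivision of this cell structure. Coning off the boundary circles of $K$ gives a flag triangulation $\Delta$ of a closed surface.

Let $P^*\subset\partial Y$ be the trivalent graph dual to $\Delta$. It has a *small* disc face for each vertex of $K$, and a *big* face for each face of $P$. Label each small face by the dimension and colour of the vertex, edge or face of $P$ that contains its centre. Up to isotopy, the homeomorphisms preserving $P$ and its colours are the same as those preserving $P^*$, these labels, and the colours of the big faces.

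**Definition 4** The closed orbifold $O(Y)$ is obtained from $Y$ by coning off all clean boundary projective planes and making all other faces of $P^*$ mirrors, with right angles along $P^*$.

Suppose there are $f$ mirrors. Glue $2^f$ copies of $Y$ along them, as prescribed by the group $\mathbb Z_2^f$. Pass to the orientation cover, cap off its boundary spheres, and take a component. This gives a closed orientable manifold $\hat Y$ with an action of a finite group $Q$ such that $\hat Y/Q=O(Y)$. We call $Y$ *large* if $\hat Y$ is aspherical. Largeness is decidable by (A1).

**Lemma 4** *Every large manifold is terminal. Every terminal manifold with infinite fundamental group is large.*

**Proof**

**Large implies terminal.** The universal cover of $O(Y)$ is $\mathbb R^3$. Let $S$ be a sphere, a two-sided projective plane or a clean disc in $Y$. In the last case move $\partial S$ into a big face. The preimage of $S$ is a locally finite union of disjoint spheres. Their stabilizers are, respectively, trivial, generated by an involution acting freely on the sphere, or generated by a reflection.

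An innermost sphere bounds a ball $B$ which is a component of the complement of the preimage. So $B$ has the same stabilizer as $\partial B$, and the quotient of $B$ embeds in $O(Y)$. In the first case it is a ball. In the second it is a cone over $\mathbb RP^2$ by Livesay's theorem [17]. In the third the fixed set in $B$ is a disc by Smith theory, so $\partial S$ bounds a disc in its face. Thus $Y$ is terminal.

**Terminal implies large.** The group of $O(Y)$ maps onto $\pi_1(Y)$, so $\pi_1(\hat Y)$ is infinite. Suppose $\pi_2(\hat Y)\neq0$. By the equivariant sphere theorem [8] there is an essential sphere $S\subset\hat Y$ which is equal to or disjoint from each of its translates. Replacing it by a parallel sphere, we may assume that its stabilizer preserves its sides.

Its image in $O(Y)$ is then a spherical 2–orbifold transverse to the singular set. So it is a sphere, a two-sided projective plane, or a disc $D$ whose boundary $c$ meets $P^*$ in $k\le3$ points. Since adjacent faces are distinct, $k\ne1$.

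We claim that $c$ bounds a disc in $\partial Y$ which meets $P^*$ in the empty set, an arc or a tripod.

- For $k=0$ this is incompressibility of the faces.
- For $k=2,3$ the curve passes through $k$ pairwise adjacent faces, at most one of them big. If all are small, the claim holds because $\Delta$ is flag.
- Suppose one face $F$ is big. Distinct boundary circles of $K$ are far apart, so the small faces adjoin the same boundary circle of $F$. By flagness we can push $c$ into $F$ across an arc or a tripod. The new curve bounds a disc in $F$, which lies on the side away from $\partial F$. Adding the track of the push gives the required disc.

By terminality, the image of $S$ in all cases bounds the quotient of a ball by a linear group. Hence $S$ bounds a ball, which is a contradiction. □

A terminal manifold which is not large therefore has finite fundamental group. By geometrization and [9, 17], it is a spherical space form, $B^3$ or $\mathbb RP^2\times I$. We call it *small*.

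**Lemma 5** *The root of a patterned manifold can be computed, together with the data needed in Lemmas 1–3.*

**Proof** Enumerate all finite sequences of S–, D– and P–reductions, in this order, along subcomplexes of subdivisions. Stop when every resulting component is either large or found by search to be a small terminal manifold. This happens eventually, by Lemma 4.

Irreducibility is inherited under gluing along discs and projective planes. Incompressibility of faces is inherited under gluing along projective planes. So the S–stage and the D–stage were complete. Discard 3–spheres after the first stage and clean balls after the second. Finally, omit redundant projective planes, which are detected by clean pieces $\mathbb RP^2\times I$. □

## 4 Homeomorphisms versus isomorphisms

Let $Y$ be large, let $O=O(Y)$, and let $G$ be its orbifold fundamental group. We use equivariant geometrization, due to Perelman, Meeks–Scott [20] and Dinkelbach–Leeb [7], in the following form.

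> Let a finite group act smoothly on a closed orientable aspherical 3–manifold. Then either it preserves a geometric structure, or it preserves a non-empty family of tori and Klein bottles which gives the geometric decomposition. In the second case it preserves a complete structure of finite volume on the complement, modelled piecewise on $\mathbb H^3$ or $\mathbb H^2\times\mathbb R$.

In the first case we regard $O$ as a single *piece*. In the second case the family lifts to a system of planes in $\mathbb R^3$, called *walls*. Let $T$ be the bipartite tree whose vertices are the walls and the complementary pieces. It has the following properties.

- A wall group is virtually $\mathbb Z^2$.
- An edge group has index one or two in its wall group, and is a self-normalizing peripheral subgroup of its piece group.
- If both pieces at a wall are Seifert fibred, their fibres have different directions in the wall.

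The invariant family can be found by search and (A1). So we can compute the graph of groups $T/G$.

Any isomorphism $G\to G'$ restricts to an isomorphism between the groups of finite manifold covers. By Waldhausen's theorem [24] and uniqueness of the geometric decomposition, it is therefore accompanied by an equivariant isomorphism $T\to T'$. The types of the pieces are preserved.

**Lemma 6** *Every isomorphism $\varphi\colon G\to G'$ is induced by a homeomorphism $O\to O'$.*

**Proof** We construct an equivariant homeomorphism of the universal covers. For hyperbolic pieces we use Mostow–Prasad rigidity. For closed Euclidean, Nil and Sol orbifolds we use the theorem of Bieberbach and its generalizations [15, 25].

The universal cover of a Seifert piece with hyperbolic base is $\tilde\Sigma\times\mathbb R$, with action
$$g(x,t)=(gx,\ \pm t+c_g(x)).$$
The kernel of the action on $\tilde\Sigma$ is the maximal virtually cyclic normal subgroup. Hence $\varphi$ induces an isomorphism of the base groups which respects peripheral subgroups. It is realized by an equivariant homeomorphism of the bases [26].

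Identify the bases, and rescale $t$ so that the subgroup $Z$ of fibre translations acts in the same way on both sides. The signs agree, since they are determined by conjugation on $Z$. The differences $c_g-c'_g$ form a cocycle of the quotient by $Z$, with values in the functions on $\tilde\Sigma$. This quotient acts properly, so a partition of unity shows that the cocycle is a coboundary. Thus a vertical shear conjugates the two actions.

On each wall take an equivariant affine map, which exists by Bieberbach's theorem. Two homeomorphisms of Euclidean 2–orbifolds inducing the same isomorphism are isotopic. So we can interpolate in a collar on each side of each wall. □

**Lemma 7** *A homeomorphism of $O$ which induces an inner automorphism of $G$ has trivial symbol on $(Y,P^*)$.*

**Proof** It has a lift $h$ to $\mathbb R^3$ which commutes with $G$. By Smith theory, a point reflection in $G$ fixes exactly one point, and a mirror reflection fixes one plane. So $h$ preserves each of these points and planes.

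Both $\mathbb R^3$ and each mirror plane have closed aspherical manifold quotients on which $h$ induces the identity of $\pi_1$. Hence $h$ preserves their orientations, and so it preserves both sides of each mirror plane.

As for any reflection group, distinct chambers are separated by a mirror plane, and so are distinct lifts of faces lying in one mirror plane. Therefore $h$ preserves every chamber and every lift of a face, together with their orientations. □

## 5 Marked isomorphisms of pieces

In this section $G$ is the group of a piece. Let $P_1,\dots,P_k$ represent its conjugacy classes of peripheral subgroups, where $k=0$ is allowed.

**Definition 5** A *marking* is a choice of a generating tuple $S_i$ for each $P_i$. An isomorphism $G\to G'$ is *marked* if it takes each $S_i$ to a conjugate of $S_i'$.

**Lemma 8** *One can decide whether a marked isomorphism exists, and compute generators of the group of marked automorphisms.*

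**Proof** Closed hyperbolic pieces are covered by (A2). Closed Euclidean, Nil and Sol pieces are covered by (A3).

In the two remaining cases let $N\subset G$ be the intersection of all subgroups of index at most $m$, and define $N'\subset G'$ in the same way. We take $m$ so large that these lie in the groups of the given orientable manifold covers. Every isomorphism takes $N$ to $N'$.

**Cusped hyperbolic pieces.** The centralizer of $N$ is trivial, so $G$ is the preimage in $\mathrm{Aut}(N)$ of a subgroup of the finite group $\mathrm{Out}(N)$. By (A4) and Mostow–Prasad rigidity we can list all isomorphisms $N\to N'$ up to conjugation. We keep those which match the two finite subgroups. This lists all isomorphisms $G\to G'$ up to conjugation.

For each of them we find by search how it permutes the peripheral classes. These subgroups are self-normalizing. So being marked is a conjugacy problem for tuples in virtually abelian groups, and this is decidable.

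**Seifert pieces with hyperbolic base.** Let $Z$ be the intersection of $N$ with the cyclic group generated by a regular fibre of the manifold cover. It consists of the elements of $N$ with finitely many conjugates, so every isomorphism takes $Z$ to $Z'$.

The group $B=G/Z$ is hyperbolic and is virtually the group of a compact surface. Each $\bar P_i=P_i/Z$ is two-ended and contains its own centralizer. By (A2) we decide whether $B$ and $B'$ are marked isomorphic. If they are not, we stop. If they are, we identify them, conjugating the $S'_i$ so that $S_i$ and $S_i'$ have the same image $\bar S_i$.

Now $G$ and $G'$ are both examples of an *extension* $(E,p,T_1,\dots,T_k)$. Here $p\colon E\to B$ is an epimorphism with infinite cyclic kernel, and $T_i$ is a lift of $\bar S_i$. An *equivalence* is an isomorphism over the identity of $B$ which takes each $T_i$ to a conjugate of the corresponding tuple by an element of the kernel.

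An equivalence is specified by a sign on the kernel and finitely many integers: one for each generator of $B$ and one for each $T_i$. The conditions on these integers are linear equations. So equivalence is decidable, and we can compute generators of the group of self-equivalences.

Let $\mathcal A$ be the group of tuples $(\psi,b_1,\dots,b_k)$ with $\psi\in \mathrm{Aut}(B)$ and $\psi(\bar S_i)=b_i\bar S_ib_i^{-1}$. Generators of $\mathcal A$ are obtained from (A2) and from the centres of the $\bar P_i$. The group $\mathcal A$ acts on equivalence classes by
$$(E,p,T_i)\longmapsto(E,\ \psi p,\ \tilde b_i^{-1}T_i\tilde b_i),$$
where $\tilde b_i$ lifts $b_i$ under $\psi p$. A marked isomorphism $G\to G'$ exists exactly when $G'$ lies in the orbit of $G$.

We claim that this orbit is finite. Its members allow only finitely many actions $w\colon B\to\{\pm1\}$ on the kernel, and only finitely many identifications of the kernel with $Z\subset P_i$. Fix these choices. The tuples then identify the part over $\bar P_i$ with $P_i$. So two such members differ by an element of the finitely generated abelian group
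$$A=H^2(B,\{\bar P_i\};\mathbb Z^w),$$
and they are equivalent if this element vanishes.

Tensor the kernel with $\mathbb Q$. The extension over each two-ended group $\bar P_i$ now splits, and we fix a complement. Each member $E$ of the orbit thereby gets a relative Euler class $e(E)\in A\otimes\mathbb Q$, which depends only on the conjugacy classes of the complements. The difference of two Euler classes is the image of the element of $A$ just described.

Every $e(E)$ is obtained from $e(G)$ by transport along an automorphism of the pair $(B,\{\bar P_i\})$, and transport preserves the integral lattices. Restriction to a surface subgroup of finite index shows that $\dim A\otimes\mathbb Q\le1$. So $e(E)$ takes finitely many values. The kernel of $A\to A\otimes\mathbb Q$ is finite, and the claim follows.

We can therefore enumerate the orbit and test whether it contains $G'$. Schreier's method gives generators of the stabilizer of $G$ in $\mathcal A$, and each of them lifts to a marked automorphism. These lifts and the self-equivalences generate all marked automorphisms. □

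## 6 Assembling the pieces

We return to the groups $G,G'$ of the whole orbifolds.

**Lemma 9** *For any walls $w,w'$ one can compute a finite list of isomorphisms $G_w\to G'_{w'}$ with the following property. Every isomorphism $G\to G'$ taking $w$ to $w'$ restricts to a member of the list, up to an inner automorphism of $G'_{w'}$.*

**Proof** Let $L\subset G_w$ and $L'\subset G'_{w'}$ be the intersections of all subgroups of index at most $m$. For large $m$ both are isomorphic to $\mathbb Z^2$ and lie in the adjacent edge groups.

There are only finitely many possible restrictions $L\to L'$, and we can list them. If an adjacent piece is hyperbolic, they come from the finite list in the proof of Lemma 8. Otherwise the restriction takes the two fibre directions to the two fibre directions, which leaves at most eight isomorphisms.

Fix such a restriction and an isomorphism $G_w/L\to G'_{w'}/L'$. The isomorphisms inducing both are the solutions of a linear system over $\mathbb Z$. Any two differ by a cocycle. Since $H^1(G_w/L;L)$ is finite, they form finitely many computable classes modulo conjugation by $L'$. □

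**Theorem 2** *Let $Y,Y'$ be large. One can decide whether the groups $G,G'$ of $O(Y),O(Y')$ are isomorphic, and compute generators of $\mathrm{Aut}(G)$.*

**Proof** If one of the orbifolds is a single piece, then so must be the other, with the same geometry, and Lemma 8 applies.

Otherwise every isomorphism is induced by an isomorphism of the graphs of groups. The latter consists of an isomorphism of the graphs and isomorphisms of the vertex and edge groups, compatible up to conjugation in the vertex groups [2]. Call a *scheme* a choice of:

1. an isomorphism $T/G\to T'/G'$;
2. for each wall vertex, a member of the list from Lemma 9;
3. for each edge $e$, an isomorphism $G_e\to G'_{e'}$, up to inner automorphisms, obtained by restricting a conjugate of the chosen wall isomorphism.

Edge groups have index at most two in wall groups, so there are finitely many schemes. By Lemma 9, every isomorphism $G\to G'$ has a scheme.

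Mark each piece group of $G$ by generators of its edge groups. Mark each piece group of $G'$ by their images under (3). A scheme comes from an isomorphism if and only if there is a marked isomorphism at every piece. Lemma 8 decides this.

Now take $G'=G$ and construct one automorphism for each realizable scheme. Any automorphism differs from one of these by an automorphism which fixes the graph and is inner on all wall and edge groups. By [16, Section 2], such an automorphism is a product of:

- an inner automorphism;
- extensions of marked automorphisms of the pieces;
- twists along edges by elements centralizing the edge groups.

Lemma 8 gives generators for the second kind. The centralizer of an edge group lies in the virtually abelian wall group, so we can compute generators for the third kind too. □

**Proof of Theorem 1** We may assume that the manifolds are connected. Compute their roots by Lemma 5. By Lemmas 1–3 it remains to list the symbols of all homeomorphisms between two terminal manifolds $Y,Y'$. If there are any, then both are small or both are large.

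**Small manifolds.** For spherical space forms a symbol only records orientations, and (A1) applies. For $B^3$ and $\mathbb RP^2\times I$ every homeomorphism of the boundary extends. The faces are discs or closed surfaces, so listing the symbols is a finite combinatorial problem.

**Large manifolds.** By Theorem 2 and Lemma 6 we can decide whether $O(Y)$ and $O(Y')$ are homeomorphic. If they are, we find by search one homeomorphism $h$ between them. We also find homeomorphisms $h_1,\dots,h_r$ of $O(Y)$ realizing generators of $\mathrm{Aut}(G)$.

By Lemma 7, the symbols of all homeomorphisms $(Y,P^*)\to(Y',P'^*)$ are the products of the symbol of $h$ with elements of the finite group generated by the symbols of the $h_i$. We keep those which respect labels and colours. □

## 7 Knotted graphs and orbifolds

**Theorem 3** *There is an algorithm which decides whether two pairs $(M,\Gamma)$ and $(M',\Gamma')$ are homeomorphic, where $M,M'$ are arbitrary compact 3–manifolds and $\Gamma,\Gamma'$ are properly embedded coloured graphs.*

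**Proof** Put one vertex on each circle component that has none. This does not change the answer. A regular neighbourhood of $\Gamma$ is a union of balls around the vertices and tubes around the edges.

On the boundary of its complement, draw the circles which separate the faces coming from balls, from tubes and from $\partial M$. Colour each face by its origin and by the colour of its vertex or edge.

By uniqueness of regular neighbourhoods, a homeomorphism of pairs gives a homeomorphism of these patterned manifolds. Conversely, a homeomorphism of the patterned manifolds extends by coning, first over the end discs of the tubes and then over the tubes and balls. Now apply Theorem 1. □

**Theorem 4** *There is an algorithm which decides whether two compact 3–orbifolds are isomorphic. They may be non-orientable, reducible or bad, and they may have mirrors and boundary.*

**Proof** A 3–orbifold is determined by its underlying polyhedron together with its strata, labelled by their local models. Let $\Gamma$ be the union of the strata of dimension at most one. It includes the isolated singular points, the corner edges, and the curves where mirrors meet the boundary. Add a vertex to each circular stratum.

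The complement of a regular neighbourhood of $\Gamma$ is a compact manifold. The neighbourhood is a union of cones around the vertices and of products (cone)$\,\times I$ around the edges. Define a pattern as in the proof of Theorem 3, with colours recording the local models. A homeomorphism of the patterned manifolds again extends by coning, and the extension preserves the labelled strata. Theorem 1 applies. □

**Corollary 1** *Compact 3–manifolds, and also compact 3–orbifolds, can be effectively listed without repetitions. There is a computable function $F$ such that any two triangulations of the same closed 3–manifold, orientable or not, with at most $n$ tetrahedra are related by at most $F(n)$ Pachner moves.*

**Proof** Enumerate triangulations and delete repetitions using Theorems 1 and 4. To compute $F(n)$, find all pairs of homeomorphic triangulations with at most $n$ tetrahedra, and connect each pair by search. □
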